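\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\uc}{uc}
\DeclareMathOperator{\dc}{dc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Id}{Id}

\title{On the Ulrich complexity of the permanent and other polynomials}
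\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove the exponential lower bound predicted in \cite{BES} for the Ulrich
complexity of $\perm_m$ when $m$ is even: if $\perm_m^r$ is the determinant
of a matrix of linear forms, then $2^{m-2}$ divides $r$. Along a sequence of
values of $m$ we obtain a super-exponential bound. We also prove the rank
bound conjectured by Buchweitz, Greuel and Schreyer for Ulrich modules on
every complex hypersurface of even degree.
\end{abstract}

\section{Introduction}

Fix a form $P\in S^m\BC^M$ of degree $m\geq 2$ in variables
$y^1,\dots,y^M$. We study identities
\begin{equation}\label{expr}
P^r=\det A(y),\qquad A(y)=\Lambda+\sum_{j=1}^M y^jX^j,\qquad
\Lambda,X^j\in\Mat_{n\times n}(\BC),
\end{equation}
with $r\geq1$. For $r=1$ the least possible $n$ is Valiant's determinantal
complexity $\dc(P)$ \cite{Val}. One may instead forbid the constant part
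$\Lambda$ and let $r$ grow. Call \eqref{expr} a {\it linear expression of
exponent $r$} if $\Lambda=0$. Its size is then $n=mr$.

The {\it Ulrich complexity} $\uc(P)$, introduced by Bl\"aser, Eisenbud and
Schreyer \cite{BES}, is the least exponent of a linear expression for which
$P\cdot A^{-1}$ has polynomial entries. For irreducible $P$, the cokernels of
such matrices are the graded Ulrich modules of rank $r$ on the hypersurface
$\{P=0\}$. Backelin and Herzog \cite{BH} showed that they always exist.

Clearly $\uc(\det_m)=1$. Write $\perm_m$ for the permanent of an $m\times m$
matrix of variables $(y^{i,j})$. The following was proposed as a possibly
more tractable relative of Valiant's conjecture.

\begin{conjecture}[Bl\"aser--Eisenbud--Schreyer \cite{BES}]\label{besconj}
The Ulrich complexity of $\perm_m$ is exponential in $m$.
\end{conjecture}

The figure put forward in \cite{BES} is $2^{m-2}$, which is the true value
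for $m=2,3$. There is an older prediction for arbitrary hypersurfaces. Let
$c(P)$ be the codimension in $\BC^M$ of the common zero set of the first
derivatives of $P$.

\begin{conjecture}[Buchweitz--Greuel--Schreyer \cite{BGS}, see also
\cite{Erman}]\label{bgsconj}
A non-free graded maximal Cohen--Macaulay module on an irreducible
hypersurface $\{P=0\}$ has rank at least $2^{\lceil c(P)/2\rceil-2}$.
\end{conjecture}

Conjecture \ref{bgsconj} holds for quadrics \cite{BEH}, and Erman
\cite{Erman} proved it for generic forms of given degree and strength. For
arbitrary complex hypersurfaces the bounds we know of are at most linear in
$c(P)$, even for Ulrich modules \cite{Bruns,BES,LR}.

For the permanent, bounds can also be imported from other models. By
\cite{Kal}, a linear expression of exponent $r$ yields a circuit for
$\perm_m$ of size polynomial in $mr$. Hence the super-polynomial circuit
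lower bound recently announced in \cite{OAI} carries over to $\uc(\perm_m)$.
To our knowledge this is the best previous bound, and it is only
quasi-polynomial. We do not use it.

\medskip

There is a parallel with the dictionary of Ikenmeyer and Landsberg \cite{IL}
between determinantal expressions and branching programs layered by degree.
They glue the last layer of a program to the first, so that the rows and
columns of the resulting matrix are arranged around a cycle of length $m$. A
linear expression can be arranged around the same cycle, but it has all its
columns in one layer and all its rows in the next. {\it We show that for the
permanent of even size, an imbalance of this kind has to be exponentially
large.}

Our results are:
\begin{itemize}
\item For even $m$ we have $\uc(\perm_m)\geq 2^{m-2}$, and no bound
$\uc(\perm_m)\leq C^m$ with constant $C$ holds for all $m$, Theorem
\ref{permthm} and Corollary \ref{permcor}.
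\item Conjecture \ref{bgsconj} holds for Ulrich modules when the degree is
even. In each fixed degree, $\uc(P)$ is at least exponential in $c(P)$,
Theorem \ref{hypthm}.
\end{itemize}
Our bound for the permanent depends on the prime factors of $m$, and it is
trivial when $m$ is prime. So we prove Conjecture \ref{besconj} along the
multiples of any fixed prime, which rules out every subexponential upper
bound, but we do not obtain an exponential bound valid for all $m$.

\section{Definitions, results, and outline}\label{defsect}

For integers $m,k\geq 2$ put
$$
D(m,k):=\prod_{p\mid m,\ p\text{ prime}}p^{\lfloor (k-2)/(p-1)\rfloor}.
$$
Say that $r\geq 1$ is a {\it border exponent} of $P$ if $P^r$ is a
coefficientwise limit of determinants of $mr\times mr$ matrices of linear
forms. The exponent of any linear expression is a border exponent. In
particular $\uc(P)$ is one.

\begin{theorem}\label{permthm}
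Every border exponent of $\perm_m$ is divisible by $D(m,m)$.
\end{theorem}

\begin{corollary}\label{permcor}\
\begin{enumerate}
\item If $m$ is even, then $2^{m-2}$ divides $\uc(\perm_m)$.
\item If $m$ is neither a prime nor a power of two, then
$\uc(\perm_m)\neq2^{m-2}$. For instance, $144$ divides $\uc(\perm_6)$.
\item There is an $\epsilon>0$ such that
$\uc(\perm_m)\geq(\epsilon\log m)^m$ for infinitely many $m$.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{hypthm}
Let $P\in S^m\BC^M$ with $c=c(P)\geq 3$. Every border exponent of $P$ is
divisible by $D(m,\lceil c/2\rceil)$. In particular, if $m$ is even, the rank
of every graded Ulrich module on $\{P=0\}$ is divisible by
$2^{\lceil c/2\rceil-2}$.
\end{theorem}

Thus on a smooth hypersurface of degree $m$ and dimension $N\geq1$ in
$\BP^{N+1}$, the rank of an Ulrich bundle is divisible by
$p^{\lfloor (N-1)/(2p-2)\rfloor}$ for every prime $p\mid m$. For quadrics
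this is sharp, as the spinor bundles show.

\begin{remark}
Both theorems have counterparts for the homogeneous matrix multiplication and
matrix powering models of \cite{IL}, provided the whole product is required
to be scalar. Suppose $A_m(y)\cdots A_1(y)=P\cdot\Id_w$ with $w\times w$
matrices of linear forms. The forms $P$ in the two theorems are irreducible,
so $\det A_1$ is a nonzero constant times a power of $P$. Hence $w$ is
divisible by $mD(m,m)$, respectively by $mD(m,\lceil c/2\rceil)$.
\end{remark}

The mechanism behind these results applies to a wider class of matrices.

\begin{definition}
An $n\times n$ matrix $A(y)$ of polynomials is {\it layered} (modulo $m$) if
its rows are given layers $\alpha_i\in\BZ/m$ and its columns are given layers
$\beta_j\in\BZ/m$, so that every monomial of $A_{i,j}$ has degree congruent
to $\alpha_i-\beta_j$. Its {\it imbalance} is
$$
\chi_A:=\sum_{i=1}^nt^{\alpha_i}-\sum_{j=1}^nt^{\beta_j}\ \in\ \BZ[t]/(t^m-1).
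$$
\end{definition}

The regular expression attached in \cite[\S3]{IL} to a degree layered
branching program is layered. Each vertex contributes one row and one column
to its own layer, so $\chi_A=0$. An $n\times n$ matrix of linear forms is
layered with all $\alpha_i=1$ and all $\beta_j=0$, so $\chi_A=n(t-1)$. The
presentation matrix of any graded maximal Cohen--Macaulay module on $\{P=0\}$
is layered as well.

\begin{theorem}\label{layerthm}
Let either $P=\perm_m$ and $k=m$, or $P\in S^m\BC^M$ with $c(P)\geq3$ and
$k=\lceil c(P)/2\rceil$. If $A$ is layered and $\det A=P^r$, then $(t-1)^k$
divides $\chi_A$. In particular, for even $m$, either $\chi_A(-1)=0$ or $A$
has size at least $2^{k-1}$.
\end{theorem}

The three theorems are proved in \S\ref{pfsect}, using a topological
obstruction set up in \S\ref{lenssect}. Since branching programs have
imbalance zero, the obstruction gives no lower bound for $\dc(\perm_m)$.

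\begin{remark}
The topological idea is classical. Adams, Lax and Phillips \cite{ALP} bound
the dimension of a real linear space of invertible complex matrices, and the
underlying obstruction is the order of the tautological line bundle in the
$K$-theory of real projective space; see also \cite{ABS}. We use lens spaces,
mapped nonlinearly to the complement of the hypersurface. Matrix
factorizations have been related to the topological $K$-theory of the link
and of the Milnor fiber in \cite{BvS,Brown}.
\end{remark}

The one property of the permanent that we need is the following.

\begin{theorem}\label{cithm}
The $m$ maximal subpermanents of an $(m-1)\times m$ matrix of variables
vanish simultaneously on a set of codimension $m$ in
$\Mat_{(m-1)\times m}(\BC)$.
\end{theorem}

For maximal minors the codimension is two, and this is where the determinant
escapes. Theorem \ref{cithm} was conjectured, and verified for small $m$, by
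Boralevi, Carlini, Micha{\l}ek and Ventura \cite{BCMV}. It is auxiliary here
and we claim no priority for it. Lacking a reference, we give a complete
proof in \S\ref{cisect}.

\medskip

Finally, a rank restriction removes the dependence on the factorization of
$m$. In an expression for $\perm_m^r$ each $X^{i,j}$ has rank at least $r$,
the degree of $\perm_m^r$ in $y^{i,j}$. Equality is the analog for powers of
the rank one condition studied in \cite{IL}.

\begin{proposition}\label{rankprop}
Suppose $\perm_m$ has a linear expression of exponent $r$ with
$\rank X^{i,j}=r$ for all $i,j$. Then $D(m',m')$ divides $r$ for every
$2\leq m'\leq m$. In particular $r\geq 2^{m-3}$.
\end{proposition}

\section{Layered matrices and lens spaces}\label{lenssect}

The group $\mu_m$ of $m$-th roots of unity acts freely by scalars on the unit
sphere $S^{2k-1}\subset\BC^k$. Put
$$
E_k:=\{z\in S^{2k-1}\mid z_k^m\in\BR_{\geq0}\}.
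$$
The sphere has a cell decomposition with one free $\mu_m$-orbit of cells in
each dimension $0,\dots,2k-1$, whose $(2k-2)$-skeleton is $E_k$
\cite[Example 2.43]{Hatcher}. A map $\gamma:E_k\to\BC^M$ is {\it equivariant}
if it is continuous and $\gamma(\zeta z)=\zeta\gamma(z)$ for all
$\zeta\in\mu_m$.

Let $L_k=S^{2k-1}/\mu_m$. For $a\in\BZ/m$, let $\cL^a$ be the line bundle on
$L_k$ obtained by dividing $S^{2k-1}\times\BC$ by the action
$\zeta\cdot(z,v)=(\zeta z,\zeta^av)$. We use two standard facts about complex
topological $K$-theory \cite[Chapter II, especially \S2.7]{Atiyah}. First,
$\widetilde K^0(S^{2k-1})=0$. Second, $t^a\mapsto[\cL^a]$ defines an
isomorphism
\begin{equation}\label{klens}
\BZ[t]/\big(t^m-1,\ (t-1)^k\big)\ \cong\ K^0(L_k).
\end{equation}

\begin{proposition}\label{obstr}
Let $\gamma:E_k\to\BC^M$ be equivariant, and let $A$ be a layered matrix that
is invertible at every point of $\gamma(E_k)$. Then $(t-1)^k$ divides
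$\chi_A$ in $\BZ[t]/(t^m-1)$.
\end{proposition}

\begin{proof}
For $\zeta\in\mu_m$ we have
$A_{i,j}(\zeta y)=\zeta^{\alpha_i-\beta_j}A_{i,j}(y)$. Therefore the map
$(z,v)\mapsto(z,A(\gamma(z))v)$ descends to an isomorphism
$$
\bigoplus_j\cL^{\beta_j}\big|_B\ \cong\ \bigoplus_i\cL^{\alpha_i}\big|_B
$$
of vector bundles on $B:=E_k/\mu_m$. So the class of $\chi_A$ in $K^0(L_k)$
restricts to zero on $B$.

The space $L_k$ is obtained from $B$ by attaching a single cell of dimension
$2k-1$. The exact sequence
$$
0=\widetilde K^0(S^{2k-1})\longrightarrow K^0(L_k)\longrightarrow K^0(B)
$$
shows that the class is already zero in $K^0(L_k)$. Now apply \eqref{klens}.
\end{proof}

\begin{lemma}\label{arith}
Let $k\geq2$. If $(t-1)^k$ divides $mr(t-1)$ in $\BZ[t]/(t^m-1)$, then
$D(m,k)$ divides $r$.
\end{lemma}

\begin{proof}
Substitute $t=1+u$ and write $(1+u)^m-1=m\,u\,g(u)$, where
$$
g(u)=\sum_{j\geq0}g_ju^j,\qquad g_j=\frac1{j+1}\binom{m-1}{j},\qquad g_0=1.
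$$
By hypothesis there is $h\in\BZ[u]$ with
$mru\equiv h(u)\,m\,u\,g(u) \pmod{u^k}$. Hence $r/g\equiv h\pmod{u^{k-1}}$ in
$\BQ[[u]]$. That is, the coefficients of $r/g$ in degrees at most $k-2$ are
integers.

Fix a prime $p\mid m$ and let $\nu$ be the $p$-adic valuation. We claim
\begin{equation}\label{val}
\nu(g_{p-1})=-1,\qquad
\nu(g_j)>-\frac j{p-1}\quad\text{for } j\geq1,\ j\neq p-1.
\end{equation}
The equality holds because $\binom{m-1}{p-1}=\prod_{i=1}^{p-1}(m-i)/i$ is
prime to $p$. For the inequality let $a=\nu(j+1)$, so that $\nu(g_j)\geq-a$.
It suffices to see that $j>a(p-1)$. This is clear if $a=0$. If $a=1$, then
$j\geq 2p-1$ because $j\neq p-1$. If $a\geq2$, then $j\geq p^a-1>a(p-1)$.

Let $e=\lfloor(k-2)/(p-1)\rfloor$. The coefficient of $u^{e(p-1)}$ in $1/g$
is the sum of the terms $(-1)^sg_{j_1}\cdots g_{j_s}$, taken over all
sequences of positive integers with $j_1+\cdots+j_s=e(p-1)$. By \eqref{val},
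the term with every $j_i=p-1$ has valuation $-e$, and all other terms have
larger valuation. So this coefficient has valuation exactly $-e$. Since
$e(p-1)\leq k-2$, multiplying it by $r$ gives an integer. Thus $p^e\mid r$.
\end{proof}

\section{Proofs of Theorems \ref{permthm}, \ref{hypthm} and
\ref{layerthm}}\label{pfsect}

\subsection{Equivariant maps that avoid the hypersurface}

\begin{lemma}\label{maplem}
Let $P$ and $k$ be as in Theorem \ref{layerthm}. There is an equivariant map
$\gamma:E_k\to\BC^M$ such that $P$ has no zero on $\gamma(E_k)$.
\end{lemma}

\begin{proof}
First let $P=\perm_m$ and $k=m$. For $w\in\Mat_{(m-1)\times m}(\BC)$, let
$p_j(w)$ be the permanent of $w$ with column $j$ deleted. By Theorem
\ref{cithm} the common zero set of the $p_j$ is a cone of codimension $m$. So
some linear subspace $W$ of dimension $m$ meets it only at the origin.
Identify $W$ with $\BC^m$, and for $w\in E_m$ define
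$$
\gamma(w)=\begin{pmatrix} w\\[2pt]
\overline{p_1(w)}\ \ \cdots\ \ \overline{p_m(w)}\end{pmatrix}
\in\Mat_{m\times m}(\BC).
$$
Expansion along the last row gives $\perm_m(\gamma(w))=\sum_j|p_j(w)|^2>0$.
Each $p_j$ has degree $m-1$, and $\overline{\zeta^{m-1}}=\zeta$ for
$\zeta\in\mu_m$. Hence $\gamma$ is equivariant.

Now let $c=c(P)\geq3$ and $k=\lceil c/2\rceil$. Take a general linear
subspace $W\subset\BC^M$ of dimension $c$. Then $\BP W$ misses the singular
locus of the projective hypersurface, and by Bertini's theorem it is
transverse to the smooth locus. Thus $P|_W$ has an isolated critical point.
By Milnor's theorem \cite[\S\S6, 9]{Milnor}, the fiber
$F=\{w\in W\mid P(w)=1\}$ of a form in $c$ variables with an isolated
critical point is $(c-2)$-connected. The group $\mu_m$ preserves $F$.

We build $\gamma:E_k\to F$ one skeleton at a time. In each dimension, extend
$\gamma$ over one cell and transport the extension to the other cells of its
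free orbit. An extension over a cell of dimension $j\geq1$ exists when
$\pi_{j-1}(F)$ is trivial. This is the case because $j\leq2k-2\leq c-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{layerthm}]
Combine Lemma \ref{maplem} with Proposition \ref{obstr}. For even $m$ we may
evaluate at $t=-1$ to get $2^k\mid\chi_A(-1)$, while $|\chi_A(-1)|\leq2n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{permthm} and \ref{hypthm}]
Take $k$ and $\gamma$ as in Lemma \ref{maplem}, and let $r$ be a border
exponent of $P$. The set $\gamma(E_k)$ is compact, so every form of degree
$mr$ sufficiently close to $P^r$ has no zero on it. Hence some $mr\times mr$
matrix $A$ of linear forms is invertible on $\gamma(E_k)$. Its imbalance is
$mr(t-1)$. Proposition \ref{obstr} and Lemma \ref{arith} give $D(m,k)\mid r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{permcor}]
The prime $2$ gives (1). In (2), $m$ has an odd prime factor $p\leq m-1$, and
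then $p\mid D(m,m)$. Also $D(6,6)=2^4\cdot3^2$.

For (3) let $m$ be the product of the primes up to $x$. The estimates of
Chebyshev and Mertens give $\log m=O(x)$ and
$\sum_{p\leq x}\frac{\log p}{p-1}=\log x+O(1)$. Therefore
\[
\log D(m,m)\geq(m-2)\sum_{p\leq x}\frac{\log p}{p-1}-\log m
\geq m\log\log m-O(m).\qedhere
\]
\end{proof}

\subsection{Expressions of minimal rank}

Here we borrow two steps from \cite[\S6]{IL}: the normalization of $\Lambda$,
and the restriction to a smaller permanent.

\begin{lemma}\label{stdlem}
In any expression \eqref{expr} with $P\neq0$ we have $\corank\Lambda\leq mr$.
If equality holds, then $P$ has a linear expression of exponent $r$.
\end{lemma}

\begin{proof}
Let $\kappa=\corank\Lambda$. Constant row and column operations bring
$\Lambda$ to the form $\operatorname{diag}(0_\kappa,\Id_{n-\kappa})$ and
multiply the determinant by a nonzero scalar. Let $A'$ be the upper left
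$\kappa\times\kappa$ block of $A$. Then $\det A$ has no terms of degree less
than $\kappa$, and its part of degree $\kappa$ is $\det A'$. So
$\kappa\leq mr$. In case of equality $\det A'$ is a nonzero multiple of
$P^r$, and we rescale a row of $A'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rankprop}]
Set $y^{i,i}=1$ for $i>m'$, and set to zero all other variables outside the
upper left $m'\times m'$ block. This gives an expression of size $mr$ for
$\perm_{m'}^r$. Its constant part $\sum_{i>m'}X^{i,i}$ has rank at most
$(m-m')r$, hence corank at least $m'r$. Apply Lemma \ref{stdlem} and Theorem
\ref{permthm}. For the last assertion take the even $m'\in\{m-1,m\}$.
\end{proof}

\section{Proof of Theorem \ref{cithm}}\label{cisect}

This section is independent of the previous two. In it, $k$ and $n$ denote
the numbers of rows and columns of a matrix.

\subsection{Subpermanents as products of linear forms}

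Let $\cA_n=\BC[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$. Identify the rows of a
$k\times n$ matrix $Y$ with the linear forms
$\ell_i=\sum_jy^{i,j}x_j\in\cA_n$. The coefficients of $\ell_1\cdots\ell_k$
are the $k\times k$ subpermanents of $Y$. Put
$$
Z_{k,n}=\{Y\in\Mat_{k\times n}(\BC)\mid \ell_1\cdots\ell_k=0\}.
$$
The set $Z_{m-1,m}$ is nonempty and is cut out by $m$ equations. So Theorem
\ref{cithm} is a consequence of the next proposition.

\begin{proposition}\label{codimprop}
For $1\leq k<n$, every component of $Z_{k,n}$ has codimension at least $n$.
\end{proposition}

The plan is to fix some of the rows and let each remaining row move in a
pencil. A component that is too large must meet a general family of this
kind. The following lemma, proved in \S\ref{pencilsect}, says that a general
family contains no vanishing product.

\begin{lemma}\label{pencillem}
Let $1\leq q\leq n-1$, and let $Q\in\cA_n$ be nonzero and homogeneous of
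degree $n-1-q$. Let $\Omega_Q$ be the set of tuples of linear forms
$(u,v)=(u_1,\dots,u_q,v_1,\dots,v_q)$ such that
$$
Q\cdot\prod_{i=1}^q(a_iu_i+b_iv_i)\neq0\quad\text{for all }
(a_1:b_1),\dots,(a_q:b_q)\in\BP^1 .
$$
Then $\Omega_Q$ is Zariski open and nonempty.
\end{lemma}

We also use Rado's theorem \cite{Rado}: finitely many subspaces $N_i$,
$i\in R$, of a vector space contain linearly independent representatives, one
from each, if and only if $\dim\sum_{i\in T}N_i\geq|T|$ for all
$T\subseteq R$.

\begin{proof}[Proof of Proposition \ref{codimprop}]
We argue by induction on $k$, starting from $Z_{1,n}=\{0\}$. Let $k\geq2$ and
let $Z$ be an irreducible component of $Z_{k,n}$. If the product of some
proper subset of the rows vanishes identically on $Z$, then $\codim Z\geq n$
by induction. So assume that no such product does.

\medskip\noindent{\it Case 1: $n=k+1$.}
Suppose $\codim Z\leq k$. Choose a general point $Y\in Z$. Then $Z$ is smooth
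at $Y$, and the product of each proper subset of the rows of $Y$ is nonzero.
Moreover, each projection of $Z$ that forgets a set of rows has constant rank
near $Y$.

Let $N=\Mat_{k\times n}(\BC)/T_YZ$. Let $N_i\subseteq N$ be the image of the
matrices supported in row $i$, and write $N_T=\sum_{i\in T}N_i$. Since
$\dim N\leq k$, there is an inclusion-minimal nonempty set $R$ of rows with
$\dim N_R\leq|R|$. We claim that one can choose linear forms $v_i$, $i\in R$,
so that
\begin{equation}\label{span}
\text{the images of the $v_i$, each placed in row $i$, span $N_R$.}
\end{equation}
This is obvious if $|R|=1$. Otherwise minimality gives $\dim N_T\geq|T|+1$
for every nonempty $T\subsetneq R$. It follows that $\dim N_R=|R|$, and
Rado's theorem proves the claim.

Let $q=|R|$, and let $Q$ be the product of the rows of $Y$ outside $R$, with
$Q=1$ if there are none. Then $Q\neq0$, and its degree is $k-q=n-1-q$.
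Condition \eqref{span} is Zariski open in $v$. By Lemma \ref{pencillem} we
may therefore fix $v$ satisfying \eqref{span} for which the Zariski open set
$$
U=\{u\in(\BC^n)^R\mid(u,v)\in\Omega_Q\}
$$
is nonempty.

Let $\Phi\subset(\BC^n)^R$ consist of the tuples $(\ell_i)_{i\in R}$ that,
together with the rows of $Y$ outside $R$, form a point of $Z$. It contains
the tuple $Y_R$ of rows of $Y$ in $R$. By the constant rank theorem, $\Phi$
is a complex manifold near $Y_R$, with tangent space $T_YZ\cap(\BC^n)^R$. The
quotient of $(\BC^n)^R$ by this tangent space is $N_R$. So by \eqref{span}
the map
$$
\Phi\times\BC^R\to(\BC^n)^R,\qquad(\ell,s)\mapsto(\ell_i+s_iv_i)_{i\in R},
$$
is a submersion at $(Y_R,0)$. Its image contains a nonempty Euclidean open
set, hence a point $u\in U$. For suitable $s$ we then have
$(u_i-s_iv_i)_{i\in R}\in\Phi$, and so $Q\cdot\prod_{i\in R}(u_i-s_iv_i)=0$.
This contradicts $(u,v)\in\Omega_Q$.

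\medskip\noindent{\it Case 2: $n>k+1$.}
The product of the first $k-1$ rows is not identically zero on $Z$. After
permuting columns, the upper left $(k-1)\times(k-1)$ subpermanent is nonzero
on a dense open subset $Z^\circ$ of $Z$.

Projection to the first $k+1$ columns maps $Z^\circ$ into $Z_{k,k+1}$, which
by what we have just proved has dimension at most $(k-1)(k+1)$. On a fiber of
this projection, each remaining column satisfies a nontrivial linear
equation, because together with the first $k-1$ columns it forms a matrix of
permanent zero. Hence
\[
\dim Z\leq(k-1)(k+1)+(k-1)(n-k-1)=kn-n.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{pencillem}}\label{pencilsect}

We first exhibit suitable pencils when $Q=1$.

\begin{lemma}\label{explicit}
In $\BC[x_0,\dots,x_q]/(x_0^2,\dots,x_q^2)$ let $\sigma=x_0+\cdots+x_q$. If
$(a_i,b_i)\neq(0,0)$ for $1\leq i\leq q$, then
$\prod_{i=1}^q(a_ix_i+b_i\sigma)\neq0$.
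\end{lemma}

\begin{proof}
For $f\in\BC[\tau]$ put $\phi(f)=\int_0^\infty f(\tau)e^{-\tau}\,d\tau$, so
that $\phi(\tau^s)=s!$. Let $G=\prod_{i=1}^q(a_i+b_i\tau)$, a nonzero
polynomial.

The element $\sigma^s$ is $s!$ times the sum of all squarefree monomials of
degree $s$. Expand the product according to the set $S$ of factors that
contribute $b_i\sigma$. The coefficient of the degree $q$ monomial that omits
$x_0$ is
$$
\sum_{S\subseteq\{1,\dots,q\}}|S|!\,\prod_{i\in S}b_i\prod_{i\notin S}a_i
=\phi(G).
$$
For $j\geq1$, the coefficient of the monomial that omits $x_j$ is the same
sum restricted to the sets containing $j$. This equals
$\phi\big(b_j\tau\,G/(a_j+b_j\tau)\big)$. Suppose all these coefficients
vanish.

Let $\lambda_1,\dots,\lambda_\rho$ be the distinct nonzero roots of $G$,
where possibly $\rho=0$. Put $\Pi=\prod_i(\tau-\lambda_i)$ and $H=G/\Pi$.
Each $\lambda_i$ is the root of some factor $a_j+b_j\tau$, so
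$\phi(\tau G/(\tau-\lambda_i))=0$. Subtracting $\phi(G)=0$ and dividing by
$\lambda_i$ gives $\phi(G/(\tau-\lambda_i))=0$. The polynomials $\Pi$ and
$\Pi/(\tau-\lambda_i)$ span the polynomials of degree at most $\rho$.
Therefore
\begin{equation}\label{moments}
\phi(Hf)=0
\end{equation}
whenever $\deg f\leq\rho$.

Next let $j\geq0$. The polynomial $\tau^{j+1}G$ vanishes at $0$, so
integration by parts gives $\phi\big(\tau^{j+1}G-(\tau^{j+1}G)'\big)=0$. The
argument of $\phi$ is $Hf_j$, where
$$
f_j=\tau^{j+1}\Pi-(j+1)\tau^j\Pi-\tau^j\cdot\tau\Pi\,\frac{G'}G .
$$
The function $G'/G$ vanishes at infinity and has only simple poles, located
among $0,\lambda_1,\dots,\lambda_\rho$. So $\tau\Pi G'/G$ is a polynomial of
degree at most $\rho$, and $f_j$ is a monic polynomial of degree $\rho+1+j$.

It follows that \eqref{moments} holds for every polynomial $f$. Taking for
$f$ the polynomial whose coefficients are conjugate to those of $H$, we get
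$\int_0^\infty|H(\tau)|^2e^{-\tau}\,d\tau=0$. This is impossible because
$H\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pencillem}]
Let $Q$ vary over all homogeneous elements of degree $n-1-q$, and let
$\Omega$ be the set of triples $(Q,u,v)$ satisfying the nonvanishing
condition of the lemma. Its complement is the projection of a closed set
along the complete variety $(\BP^1)^q$. Hence $\Omega$ is Zariski open, and
so is each $\Omega_Q$.

It follows that the set $\mathcal G$ of all $Q$ with $\Omega_Q\neq\emptyset$
is open. It is stable under multiplication by nonzero scalars, and under the
automorphisms of $\cA_n$ that rescale the variables. It contains every
squarefree monomial of degree $n-1-q$, by Lemma \ref{explicit} applied to the
$q+1$ variables missing from that monomial.

Given $Q\neq0$, replace each $x_j$ by $s^{2^j}x_j$. Distinct squarefree
monomials acquire distinct powers of $s$. After division by the lowest power
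that occurs, the result tends to a nonzero multiple of a monomial as
$s\to0$. So it lies in $\mathcal G$ for small $s\neq0$, and therefore
$Q\in\mathcal G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALP}
J.~F. Adams, P.~D. Lax, and R.~S. Phillips, \emph{On matrices whose real
linear combinations are nonsingular}, Proc. Amer. Math. Soc. \textbf{16}
(1965), 318--322.

\bibitem{Atiyah}
M.~F. Atiyah, \emph{$K$-theory}, W.~A. Benjamin, 1967.

\bibitem{ABS}
M.~F. Atiyah, R.~Bott, and A.~Shapiro, \emph{Clifford modules}, Topology
\textbf{3} (1964), suppl.~1, 3--38.

\bibitem{BH}
J.~Backelin and J.~Herzog, \emph{On Ulrich-modules over hypersurface rings},
Commutative Algebra (Berkeley, 1987), MSRI Publ. 15, Springer, 1989, 63--68.

\bibitem{BES}
M.~Bl\"aser, D.~Eisenbud, and F.-O. Schreyer, \emph{Ulrich complexity},
Differential Geom. Appl. \textbf{55} (2017), 128--145.

\bibitem{BCMV}
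A.~Boralevi, E.~Carlini, M.~Micha{\l}ek, and E.~Ventura, \emph{On the
codimension of permanental varieties}, Adv. Math. \textbf{461} (2025).

\bibitem{Brown}
M.~K. Brown, \emph{Kn\"orrer periodicity and Bott periodicity}, Doc. Math.
\textbf{21} (2016), 1459--1501.

\bibitem{Bruns}
W.~Bruns, \emph{The Eisenbud--Evans generalized principal ideal theorem and
determinantal ideals}, Proc. Amer. Math. Soc. \textbf{83} (1981), 19--24.

\bibitem{BEH}
R.-O. Buchweitz, D.~Eisenbud, and J.~Herzog, \emph{Cohen--Macaulay modules on
quadrics}, Lecture Notes in Math. 1273, Springer, 1987, 58--116.

\bibitem{BGS}
R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer, \emph{Cohen--Macaulay
modules on hypersurface singularities II}, Invent. Math. \textbf{88} (1987),
165--182.

\bibitem{BvS}
R.-O. Buchweitz and D.~van Straten, \emph{An index theorem for modules on a
hypersurface singularity}, Mosc. Math. J. \textbf{12} (2012), 237--259.

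\bibitem{Erman}
D.~Erman, \emph{Matrix factorizations of generic polynomials},
arXiv:2112.08864 (2021).

\bibitem{Hatcher}
A.~Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem{IL}
C.~Ikenmeyer and J.~M. Landsberg, \emph{On the complexity of the permanent in
various computational models}, J. Pure Appl. Algebra \textbf{221} (2017),
2911--2927.

\bibitem{Kal}
E.~Kaltofen, \emph{Factorization of polynomials given by straight-line
programs}, Randomness and Computation, Adv. Comput. Res. 5, JAI Press, 1989,
375--412.

\bibitem{LR}
A.~F. Lopez and D.~Raychaudhury, \emph{A lower bound on the Ulrich complexity
of hypersurfaces}, preprint (2025).

\bibitem{Milnor}
J.~Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math.
Studies 61, Princeton University Press, 1968.

\bibitem{OAI}
OpenAI, \emph{Circuit lower bounds for Hamiltonian cycle and the permanent},
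OpenAI Math Release preprint, November 24, 2026.

\bibitem{Rado}
R.~Rado, \emph{A theorem on independence relations}, Quart. J. Math. Oxford
\textbf{13} (1942), 83--89.

\bibitem{Val}
L.~G. Valiant, \emph{Completeness classes in algebra}, Proc. 11th ACM STOC,
1979, 249--261.

\end{thebibliography}

\end{document}
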